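# The pro-ℓ Grothendieck conjecture for non-isotrivial curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the geometrically pro-ℓ Hom-form of Grothendieck's anabelian conjecture over finitely generated fields of positive characteristic, when the target curve is not isotrivial. We also prove the Isom-form for non-isotrivial curves over function fields with arbitrary constant field, such as $\mathbb C(t)$ or $\overline{\mathbb F}_p(t)$. Thus a non-isotrivial family of hyperbolic curves is determined, up to Frobenius, by its geometric outer pro-ℓ monodromy. As a corollary, Stix's criterion for extending curves holds with a single prime.

## 1. Introduction

Let $K$ be a field and ℓ a prime invertible in $K$. For a hyperbolic curve $X/K$, let $\Delta_X$ be the maximal pro-ℓ quotient of its geometric fundamental group, and let
$$1\to\Delta_X\to\Pi_X\to G_K\to1$$
be the corresponding quotient of $\pi_1(X)$. Since $\Delta_X$ has trivial centre, this extension is equivalent to the outer monodromy $G_K\to\operatorname{Out}(\Delta_X)$.

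Stix [St] showed that outer monodromy detects whether a family of curves extends, and whether it is constant. His motivation was Grothendieck's expectation that fundamental groups control the geometry of $\mathcal M_{g,n}$. We show that the monodromy determines the family itself.

In characteristic zero, let $\operatorname{Mor}(X,Y)$ be the set of dominant $K$-morphisms. In characteristic $p$, Frobenius induces isomorphisms of fundamental groups and must be inverted. There we let $\operatorname{Mor}(X,Y)$ be the set of dominant morphisms between the perfections over $K^{\rm perf}$, that is, $\varinjlim_n\operatorname{Hom}^{\rm dom}_K(X,Y^{(p^n)})$. Let $\operatorname{Iso}(X,Y)$ be the subset of invertible morphisms.

**Theorem A.** *Let $K$ be finitely generated over its prime field $k$. Let $X,Y$ be hyperbolic curves over $K$, and assume that $Y_{\bar K}$ does not descend to $\bar k$. Then*
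$$\operatorname{Mor}(X,Y)\longrightarrow\operatorname{Hom}^{\rm open}_{G_K}(\Pi_X,\Pi_Y)/\operatorname{Inn}(\Delta_Y)$$
*is bijective.*

**Theorem B.** *Let $K$ be finitely generated over an arbitrary field $k$. Let $X,Y$ be hyperbolic curves over $K$, and assume that $Y_{\bar K}$ does not descend to $\bar k$. Then*
$$\operatorname{Iso}(X,Y)\longrightarrow\operatorname{Isom}^{c}_{G_K}(\Pi_X,\Pi_Y)/\operatorname{Inn}(\Delta_Y)$$
*is bijective.*

The superscript $c$ means that the sets of cuspidal inertia subgroups correspond. For proper curves this is no condition.

**Corollary C.** *Let $S$ be a normal variety over an algebraically closed field. Let $Y/S$ be a non-isotrivial family of hyperbolic curves, with monodromy $\rho:\pi_1(S)\to\operatorname{Out}^c(\Delta_Y)$.*

1. *The centraliser of the image of $\rho$ is the finite automorphism group of the generic fibre.*
2. *Any family whose monodromy is conjugate to $\rho$ has the same generic fibre, up to Frobenius twists in characteristic $p$.*

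**Corollary D.** *Let $S$ be a normal connected excellent scheme on which ℓ is invertible, let $U\subset S$ be dense open, and let $2g-2+n>0$. A curve in $\mathcal M_{g,n}(U)$ extends to $S$ if and only if its outer pro-ℓ monodromy factors through $\pi_1(S)$.*

### Previous results

Mochizuki [Mo1] proved the pro-ℓ Hom-form over sub-ℓ-adic fields. This contains the characteristic zero case of Theorem A.

In characteristic $p$, Stix [St1, St2] proved the Isom-form for non-isotrivial curves over finitely generated fields, using the whole tame fundamental group. Tsujimura [Ts1] treated pro-Σ groups where Σ omits finitely many primes, and Yamaguchi [Ya] treated solvable quotients. These results rest on the theory over finite fields [Ta, Mo2, ST], which needs infinitely many primes. Theorem A uses one prime and allows all open homomorphisms.

Over algebraically closed constant fields, Corollary C(1) was known for special families, notably the universal curves over moduli stacks (Hoshi–Mochizuki [HM1]) and over Hurwitz stacks (Tsujimura [Ts2]). Corollary C(2) is a pro-ℓ version, in every characteristic, of the rigidity theorem of Imayoshi–Shiga [IS], which assumes conjugacy in the discrete mapping class group.

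Corollary D is the statement proposed in [St, 2.11(b)]. Outside characteristic zero, the criterion proved there uses all pairs of large primes.

To my knowledge, Theorem A in positive characteristic and Theorem B are new. We make no claim about isotrivial targets, or about the Hom-form over algebraically closed constant fields.

### Method

Suppose $K$ is the function field of a curve $B$. Pulling back the diagonal along a homomorphism of fundamental groups gives a "virtual graph" $\Gamma$ in the cohomology of a projective threefold with generic fibre $X\times Y$. On a true graph, the Néron–Tate height $H$ of "$f(x)-y$" vanishes. An ℓ-divisibility argument shows that $H\cdot\Gamma=0$ also holds for the virtual graph. The Hodge index theorem then forces $H$ to have degree zero on an actual curve, which is the required graph.

The last step adapts the study of kernels of nef and big classes by Luo [Lu] and Hu–Xiao [HX]. For local heights in terms of fundamental groups, compare Betts [Be].

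We use standard facts on stable curves, toroidal embeddings and pro-ℓ surface groups, and the following four results.

* **(T)** For abelian varieties over a finitely generated field, $V_\ell$ is semisimple and $\operatorname{Hom}(A,A')\otimes\mathbb Q_\ell=\operatorname{Hom}_{\rm Gal}(V_\ell A,V_\ell A')$ (Tate, Zarhin, Mori, Faltings; see [FW, MB]).
* **(A)** The relative dualising sheaf of a generically smooth, non-isotrivial stable curve over a smooth projective curve is ample (Arakelov, Szpiro [Sz]).
* **(N)** Over the function field of a curve, the canonical adelic metric of a symmetric ample bundle on an abelian variety is a uniform limit of metrics given by nef models, and the intersection numbers converge [Zh].
* **(S)** If $D_1,D_2$ are nef on a projective threefold and $D_1^3>3D_1^2D_2$, then $D_1-D_2$ is big (Siu; the proof in [La, 2.2.15] works in every characteristic).

## 2. Setting

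In §§2–7, $k$ is an uncountable algebraically closed field and $B/k$ is a smooth projective connected curve. Put $K=k(B)$, and let $U\subset B$ be an affine hyperbolic open subset. Fix $\mathbb Z_\ell(1)\cong\mathbb Z_\ell$. Let $X,Y$ be proper hyperbolic curves over $K$ such that:

* they have stable models $\mathcal X,\mathcal Y$ over $B$ that are smooth over $U$;
* the ℓ-torsion of their Jacobians is $K$-rational;
* the dual graphs of the fibres have no loops and no separating edges;
* $Y$ is not isotrivial.

Write $g$ for the genus of $Y$ and $J$ for its Jacobian. Put $T=T_\ell J$, $V=T\otimes\mathbb Q$ and $\omega=\omega_{\mathcal Y/B}$. The Weil pairing is $(\ ,\ )$, and † denotes adjoints.

A *model* is a projective variety $\mathcal S$ dominating $B$ for which $\mathcal S_U\subset\mathcal S$ is a toroidal embedding. Let $\pi(\mathcal S)$ be the maximal pro-ℓ quotient of $\pi_1(\mathcal S_U)$. We also write $\pi(U),\pi(X),\pi(Y)$. There is an exact sequence $1\to\Delta_Y\to\pi(Y)\to\pi(U)\to1$; compare [St, 2.7]. Fibre products of $X_U$ and $Y_U$ over $U$, and their ℓ-covers, are pro-ℓ $K(\pi,1)$ spaces.

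A geometric point $s$ of a model has a toric lattice $N_s$ and a local fundamental group $I_s=N_s\otimes\mathbb Z_\ell$. A point $\tilde s$ above $s$, in the normalisation $\tilde{\mathcal S}$ of $\mathcal S$ in the universal pro-ℓ cover, gives a homomorphism $I_s\to\pi(\mathcal S)$. The *cone* at $\tilde s$ is the image of the part of $N_s\otimes\mathbb Z_{(\ell)}$ lying in the toric cone. At the generic point of a boundary divisor, the canonical generator of $I_s$ is called a *meridian*.

The theorems will follow from two propositions.

**Proposition 2.1.** *Let $f:\pi(X)\to\pi(Y)$ be an open homomorphism over $\pi(U)$. Suppose that the induced map $\varphi:V_\ell J_X\to V$ lies in $\operatorname{Hom}(J_X,J)\otimes\mathbb Q_\ell$. Then there are a smooth proper connected curve $C/\bar K$ and nonconstant maps $p:C\to X_{\bar K}$ and $q:C\to Y_{\bar K}$ with $\varphi p_*=q_*$.*

**Proposition 2.2.** *The group of automorphisms of $\pi(Y)$ over $\pi(U)$ has finite image in $\operatorname{GL}(V)$.*

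## 3. Homomorphisms near a singular fibre

Fix a point $\tilde b\in\tilde B$ above $b\in B\setminus U$, with meridian $t_b$. In this section we work inside the preimages of $\langle t_b\rangle$ in $\pi(X)$ and $\pi(Y)$.

Let $\mathcal T_Y$ be the profinite dual graph of the fibre of $\tilde{\mathcal Y}$ over $\tilde b$. It is the limit of the dual graphs of the stable reductions of the geometric ℓ-covers of $Y$. Its quotient by $\Delta_Y$ is the dual graph $\Sigma_Y$ of $\mathcal Y_b$.

Each vertex $y$ has a meridian $t_y$ above $t_b$. An edge $e$ from $y$ to $y'$ has stabiliser
$$I_e=\langle t_y,\gamma_e\rangle\cong\mathbb Z_\ell^2,\qquad t_{y'}=t_y\gamma_e^{n_e}.$$
Here $\gamma_e\in\Delta_Y$ is the vanishing cycle and $n_e$ is the thickness of the node. We give $e$ length $n_e$, so that the point at distance $r$ from $y$ corresponds to the ray through $t_y\gamma_e^r$. We use the same notation for $X$.

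**Lemma 3.1.** *For distinct edges $e,e'$ of $\mathcal T_Y$, the group $I_e\cap I_{e'}$ is trivial unless they share a vertex $y$, in which case it is $\langle t_y\rangle$. Hence an element of $I_e$ that is not a power of the meridian of an endpoint has centraliser $I_e$.*

*Proof.* Work over the henselisation at $b$. After passing to a cover and a finite base extension, and replacing elements by powers, we may assume that all components of the special fibre have positive genus. For every $n$ there is then a finite étale Galois ℓ-cover of the stable model whose degree on each component is divisible by $\ell^n$. Since $\operatorname{Pic}^0$ is ℓ-divisible, every line bundle acquires an $\ell^n$-th root on this cover.

Apply this to $\mathcal O(D)$, for a vertical Cartier divisor $D$. The root gives a $\mathbb Z/\ell^n$-valued character of an open subgroup containing all the $I_e$. On each $I_e$ it is the Kummer character of a local equation of $D$. So if $\tau=t_y^{r}t_{y'}^{r'}\in I_e$, with $r,r'\in\mathbb Q_\ell$, then $r\operatorname{ord}_yD+r'\operatorname{ord}_{y'}D$ depends only on $\tau$ and not on $e$.

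Every component is $\mathbb Q$-Cartier, so the formal sum $r[y]+r'[y']$ depends only on $\tau$. This holds at all sufficiently high levels, hence in $\mathcal T_Y$. Finally, an edge of $\mathcal T_Y$ is determined by its two distinct endpoints, because the tower contains the ℓ-covers of all the dual graphs. ∎

**Lemma 3.2.** *An open homomorphism $f:\pi(X)\to\pi(Y)$ over $\pi(U)$ maps each cone of $\mathcal X$ into a cone of $\mathcal Y$. It therefore induces a map $f_b:\Sigma_X\to\Sigma_Y$ that sends each edge, by a rational affine map, into an edge or to a vertex.*

*Proof.* **Step 1: if $\gamma=f(\gamma_e)\ne1$, then $\gamma$ fixes an edge of $\mathcal T_Y$.** This step follows [HM2, §1].

Take an open normal subgroup $\Delta''\subset\Delta_Y$ not containing $\gamma$, and put $\Delta'=\langle\gamma\rangle\Delta''$. In the rational homology of a stable curve, the vanishing cycles span the image of the logarithm of monodromy. Apply this to the covers given by $f^{-1}(\Delta')$ and $\Delta'$. It shows that $\gamma$ lies in the span of the vanishing cycles in $(\Delta')^{\rm ab}$, this span being saturated.

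Thus the cyclic ℓ-group $\Delta'/\Delta''$ is generated by edge stabilisers, and hence by one of them. So $\gamma$ fixes an edge at level $\Delta''$. Compactness proves the claim.

**Step 2: the images of meridians.** Put $\sigma_x=f(t_x)$ for each vertex $x$ of $\mathcal T_X$. Let $\mathcal T^0$ be a connected component of $\mathcal T_X$ as an abstract graph. It surjects onto every finite level, so its stabiliser is dense in $\Delta_X$.

Suppose first that all $f(\gamma_e)$ are trivial. Then $\sigma_x$ is constant on $\mathcal T^0$ and centralises the open subgroup $f(\Delta_X)$. The local monodromy on $V$ is then trivial. As there are no separating nodes, $\mathcal Y_b$ is smooth. Its meridian $t_y$ centralises $\Delta_Y$, and open subgroups of $\Delta_Y$ have trivial centraliser in $\Delta_Y$. Hence $\sigma_x=t_y$, and we are done.

Now suppose that some $f(\gamma_e)$ is nontrivial. For each such $e$, Step 1 and Lemma 3.1 give $f(I_e)\subset I_{e'}$ for some edge $e'$. Along the other edges $\sigma_x$ does not change. So every $\sigma_x$ lies in some $I_{e'}$.

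**Step 3: a maximum principle.** Orient the edges of $\Sigma_Y$. Call $x$ *inner* if $\sigma_x$ is not the meridian of a vertex. For inner $x$ we have $\sigma_x=t_y\gamma_{e'}^{r(x)}$, with a unique oriented edge $e'$ and a unique $r(x)\in\mathbb Z_\ell$. The number $r(x)$ depends only on the image of $x$ in $\Sigma_X$.

By Lemma 3.1, $f(I_e)\subset I_{e'}$ for every edge $e$ at an inner vertex $x$. So the other endpoint $x_e$ also has a coordinate $r(x_e)$ on $e'$. This coordinate is $0$ or $n_{e'}$ if $x_e$ is not inner.

At any vertex $x$ of $\Sigma_X$, the outgoing vanishing cycles sum to zero in homology. Thus
$$\sum_{e\text{ leaving }x}\chi(f(\gamma_e))=0\qquad\text{for all }\chi\in\operatorname{Hom}(\Delta_Y,\mathbb Z_\ell).\tag{3.1}$$
Since $e'$ is nonseparating, we can choose $\chi(\gamma_{e'})\neq0$. For inner $x$ this gives
$$\sum_e\frac{r(x_e)-r(x)}{n_e}=0 .$$

Not all vertices are inner: otherwise $e'$ would be constant on $\mathcal T^0$, and $f(\Delta_X)\subset I_{e'}$ would be abelian. So on each connected component of the inner vertices of $\Sigma_X$, the function $r$ solves a Dirichlet problem with positive weights and nonempty boundary. The boundary values lie in $\{0,n_{e'}\}$. The solution is unique, rational, and takes values in $[0,n_{e'}]$.

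Hence the meridians at the two ends of any edge of $\mathcal T_X$ map into a single cone. ∎

## 4. Cohomology classes on compactifications

### 4.1 Marked extensions

A *marked extension* on a model $\mathcal S$ is a central extension $\mathcal E$ of $\pi(\mathcal S)$ by $\mathbb Z_\ell$, together with lifts $I_s\to\mathcal E$ for all points $\tilde s$. The lifts must be compatible with conjugation and generisation. They are determined by the lifts of the meridians.

For $S'\to\mathcal S$ étale, consider the lifts of the tautological $\pi(\mathcal S)$-torsor on $S'_U$ to an $\mathcal E/\ell^n\mathbb Z_\ell$-torsor with the prescribed local monodromy. Such lifts exist étale locally, because finite ℓ-covers are locally Kummer covers. Two lifts differ by a $\mathbb Z/\ell^n$-torsor with trivial local monodromy, which extends to $S'$.

The lifts therefore form a gerbe on $\mathcal S$. Letting $n$ vary gives a class
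$$[\mathcal E]\in H^2(\mathcal S,\mathbb Z_\ell).$$
This class is additive and commutes with pullback along morphisms of models. If $\mathcal E$ has a splitting modulo $\ell^n$, then $[\mathcal E]$ vanishes modulo $\ell^n$ on any open set where the splitting agrees with the marking.

Let $\mathcal L$ be a line bundle on $\mathcal S$, and suppose $\mathcal S_U$ is a pro-ℓ $K(\pi,1)$. Then the pro-ℓ fundamental group of the $\mathbb G_m$-torsor $\mathcal L^\times_U$ is a central extension, marked by local generators of $\mathcal L$. Its gerbe is the gerbe of $\ell^n$-th roots of $\mathcal L$, so its class is $c_1(\mathcal L)$.

### 4.2 Virtual pullback

Let $W=Y\times Y$. Above $b$, the cone complex of $\mathcal Y\times_B\mathcal Y$ is the cone over $\Sigma_Y\times\Sigma_Y$. Let $\mathcal W$ be the model obtained by cutting each square $e\times e$ along its diagonal.

The closure $\mathcal D\cong\mathcal Y$ of the diagonal is a Cartier divisor on $\mathcal W$. Near a node $xy=t^n$ it has equation $x_1/x_2=1$. Hence
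$$\mathcal O(\mathcal D)|_{\mathcal D}\cong\omega^{-1}.\tag{4.1}$$

Let $\pi_0\subset\pi(\mathcal W)=\pi(Y)\times_{\pi(U)}\pi(Y)$ be the diagonal subgroup. For an open subgroup $P$ of $\pi(\mathcal W)$, let $\mathcal W_P\to\mathcal W$ be the associated finite normal cover. If $P\supset\pi_0$, then $\mathcal D$ lifts to a divisor $\mathcal D_P\subset\mathcal W_P$. The local groups along $\mathcal D$ lie in $\pi_0$, so the cover is étale along $\mathcal D_P$. In particular, $\mathcal D_P$ is Cartier.

A *virtual morphism* $F:\mathcal S\rightsquigarrow\mathcal W_P$ is a homomorphism $\pi(\mathcal S)\to P$ over $\pi(U)$ that maps every cone into a cone.

**Lemma 4.1.** *A virtual morphism induces a homomorphism $F^*:\operatorname{Pic}(\mathcal W_P)\to H^2(\mathcal S,\mathbb Z_\ell)$. It is compatible with morphisms $\mathcal S'\to\mathcal S$, with covering maps and with deck transformations. For an actual morphism it is the usual pullback.*

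*Proof.* Pull back the extension of $\mathcal L$ along $F$, and mark each local group using a cone into which its cone maps. All the assertions follow once we know that the lift of an element $\tau\neq1$ of a cone of $\mathcal W_P$ depends only on $\tau$.

The ray through $\tau$ defines a toroidal divisorial valuation on the universal cover. The lift can be computed from a generator of $\mathcal L$ at that valuation. It remains to see that $\tau$ determines the valuation.

The image of $\tau$ in $\pi(U)$ determines $\tilde b$, since distinct cuspidal inertia groups of $\pi(U)$ intersect trivially. By Lemma 3.1, the two components of $\tau$ determine a pair of rational points on the dual graph of every cover of $Y$. Such pairs parametrise the toroidal divisorial valuations of the product of the stable models. ∎

### 4.3 Height classes

A *test surface* is a smooth two-dimensional model $\mathcal C$ with simple normal crossings boundary. Call $a\in H^1(\pi(\mathcal C),V)$ *admissible* if $a(t)\in(t-1)V$ for every meridian $t$.

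The Kummer class of a $U$-morphism $\mathcal C_U\to J_U$ is admissible. Indeed, over the strict henselisation $R$ at a boundary divisor, a multiple of the morphism lies in the identity component $J^0(R)$, which is ℓ-divisible.

Let $\mathcal P$ be the Poincaré bundle on $J\times J$, normalised to be ample on the diagonal. Let $\hat{\mathcal P}$ denote it with its canonical adelic metric. For a suitable sign of the Weil pairing, the pro-ℓ fundamental group of $\mathcal P_U^\times$ is $(\mathbb Z_\ell\times T\times T)\rtimes\pi(U)$, with the Heisenberg law
$$(z_1,v_1,w_1)(z_2,v_2,w_2)=(z_1+z_2+(v_1,w_2),\,v_1+v_2,\,w_1+w_2).$$

Let $a,a'$ be admissible $T$-valued cocycles. Pulling back this group gives a central extension of $\pi(\mathcal C)$, which we mark as follows. For a meridian $t$, write $a(t)=(t-1)\alpha$ and $a'(t)=(t-1)\alpha'$. Lift $t$ to the conjugate of $(0,0,0;t)$ by $(0,-\alpha,-\alpha')$. The central coordinate of this lift is
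$$-(\alpha,a'(t)).\tag{4.2}$$

This does not depend on $\alpha$, since invariants of $t$ are orthogonal to $(t-1)V$. The lift is equivariant under conjugation, so the two lifts at a crossing commute. Its powers are given by the same rule applied to the powers of $t$. After multiplying $a'$ by a power of ℓ, all the lifts are integral.

Changing a cocycle by a coboundary amounts to a conjugation, and the construction is bilinear. So for admissible classes we obtain a bilinear pairing
$$\langle a,a'\rangle\in H^2(\mathcal C,\mathbb Q_\ell).$$

**Lemma 4.2.** *If $a,a':\mathcal C_U\to J_U$ are morphisms and $D$ is a divisor on $\mathcal C$, then $\langle a,a'\rangle$ is a rational divisor class and*
$$\langle a,a'\rangle\cdot D=(a,a')^*\hat{\mathcal P}\cdot D .$$

*Proof.* By bilinearity, we may assume that $a,a'\in J^0(R)$ at every boundary divisor. There the canonical metric is given by the extension of the biextension $\mathcal P$ to $J^0\times J^0$.

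A generator of $(a,a')^*\mathcal P$ over $R$ has a compatible system of ℓ-power roots for the first partial group law, since it is an $R$-point of a semiabelian scheme. The lift of $t$ that it defines is therefore conjugate to an element $(0,0,w;t)$. This is the lift (4.2).

So $\langle a,a'\rangle$ is the class of the line bundle on $\mathcal C$ that agrees with $(a,a')^*\hat{\mathcal P}$ over $U$ and at the generic points of the boundary. The curvature of a divisor on $\mathcal C$ is supported at the generic points of vertical curves, which gives the formula. ∎

## 5. A vanishing theorem

Let $\delta\in H^1(\pi(\mathcal W),T)$ be the Kummer class of $(y_1,y_2)\mapsto y_1-y_2$. Let $\omega_2$ be the pullback of $\omega$ from the second factor.

For a virtual morphism $F:\mathcal C\rightsquigarrow\mathcal W$, the class $F^*\delta$ is admissible. This is because $F$ sends each meridian to a power of the meridian of a divisorial valuation of $W$.

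**Proposition 5.1.** *Let $\mathcal C$ be a test surface, let $F:\mathcal C\rightsquigarrow\mathcal W$ be a virtual morphism, and put $\Phi=F^*\mathcal O(\mathcal D)$. Then $\Phi\cdot x=0$ in each of the following cases:*

*(a) $x=\langle F^*\delta,a'\rangle$, with $a'$ admissible;*

*(b) $x=F^*(\mathcal O(\mathcal D)\otimes\omega_2)$;*

*(c) $x$ is the class of a boundary component whose meridian maps to a ray off the diagonal of $\Sigma_Y\times\Sigma_Y$.*

*Proof.* After scaling $a'$, the class $x$ comes from a marked extension $\mathcal E$. The group $G=\pi(\mathcal C)$ acts through $F$ on the profinite set $\Omega=\pi(\mathcal W)/\pi_0$. We first check:

(∗) Over the stabiliser $G_w$ of any $w\in\Omega$, the extension $\mathcal E$ has a splitting that agrees with the marking on every power $t^m\in G_w$ of a meridian, where $m\in\mathbb Z_\ell$.

Conjugating $F$, we may assume $G_w=F^{-1}(\pi_0)$.

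* In case (a), choose the cocycle $\delta$ to vanish on $\pi_0$, and use the splitting with central coordinate zero. In (4.2), applied to $t^m$, we can take $\alpha=0$.
* In case (b), use the splitting given by (4.1). If $F(t)^m\in\pi_0$ with $m\neq0$, then $F(t)$ lies in a cone along $\mathcal D$, by Lemma 3.1. So its lift is computed by the same trivialisation.
* In case (c), $\mathcal E$ is the trivial extension, and its marking is trivial except at the given component. By Lemma 3.1, no nontrivial power of a meridian of that component lies in $G_w$.

For open $P\supset\pi_0$, let $\nu:\mathcal C_P\to\mathcal C$ be the normal, possibly disconnected, cover attached to the $G$-set $\pi(\mathcal W)/P$. Let $\mathcal C_P^\circ$ be the complement of the finitely many points above the crossings of the boundary. Fix $n$. We claim that, for small enough $P$,
$$\nu^*x=0\quad\text{in }H^2(\mathcal C_P^\circ,\mathbb Z/\ell^n).\tag{5.1}$$

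Let $G_{w,P}$ be the stabiliser of the image of $w$ in $\pi(\mathcal W)/P$. Modulo $\ell^n$, the splitting in (∗) extends to some $G_{w,P}$. Consider the pairs $(t,m)$ with $t^m\in G_{w,P}$ at which it disagrees with the marking. They form a compact set. By (∗), these sets have empty intersection as $P$ shrinks, so one of them is empty. For that $P$, (5.1) holds on the component determined by $w$. Compactness of $\Omega$ gives a single $P$ that works for all $w$.

On each component, $F$ lifts to a virtual morphism $\mathcal C_P\rightsquigarrow\mathcal W_P$. Pulling back $\mathcal O(\mathcal D_P)$ gives an **integral** class $\Phi_P\in H^2(\mathcal C_P,\mathbb Z_\ell)$. Moreover,
$$\Phi\cdot x=\Phi_P\cdot\nu^*x.\tag{5.2}$$
To see this, we may take $P=N\pi_0$ with $N$ open and normal. On $\mathcal W_N$, the pullback of $\mathcal D$ is the sum of $[\pi(\mathcal W):P]$ translates of the pullback of $\mathcal D_P$. Pull this relation back by Lemma 4.1 and intersect with $x$.

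Since $\mathcal C_P\setminus\mathcal C_P^\circ$ is finite, $\Phi_P$ lifts to $H^2_c(\mathcal C_P^\circ,\mathbb Z_\ell)$. Now (5.1) and (5.2) give $\Phi\cdot x\equiv0\pmod{\ell^n}$. This holds for every $n$. ∎

## 6. Proof of Proposition 2.1

### Step 1: the virtual graph

Put $Z=X\times Y$. By Lemma 3.2 and toroidal resolution, there is a smooth projective toroidal modification $\mathcal Z\to\mathcal X\times_B\mathcal Y$, with simple normal crossings boundary, such that $F=f\times1$ is a virtual morphism $\mathcal Z\rightsquigarrow\mathcal W$.

Above $b$, the model $\mathcal Z$ corresponds to a triangulation of $\Sigma_X\times\Sigma_Y$. We choose it so fine that the images of each simplex under $(x,y)\mapsto f_b(x)$ and $(x,y)\mapsto y$ have diameter less than $1/3$. Set
$$\Gamma=F^*\mathcal O(\mathcal D)\in H^2(\mathcal Z,\mathbb Z_\ell).$$

### Step 2: Γ is algebraic

In this step we work over $U$, where $\langle\ ,\ \rangle$ is the cup product followed by the Weil pairing. "Algebraic" means a $\mathbb Q_\ell$-combination of divisor classes, or of Kummer classes of morphisms to $J_U$.

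Let $\xi=K_Y/(2g-2)$, and let $u\in H^1(Y_U,V)$ be the class of $y\mapsto y-\xi$. Define $u_X$ similarly. On $W_U$ we have $\langle u_1,u_2\rangle=\xi_1+\xi_2-\mathcal D$, and hence $\langle u,u\rangle=2g\xi$.

Put $v=f^*u$. Then $v=\varphi u_X+c$ for some $c\in H^1(U,V)$. On $Z_U$,
$$F^*\delta=v-u,\qquad\Gamma=-\langle v,u\rangle+\frac{\langle v,v\rangle+\langle u,u\rangle}{2g}.\tag{6.1}$$
Since $\delta$ vanishes on the diagonal, $\mathcal D\cup\delta=0$ on $W_U$. The $K(\pi,1)$ property lets us pull this back, so $\Gamma\cup(v-u)=0$ on $Z_U$.

The map $\varphi$ is surjective. By semisimplicity there is $\psi\in\operatorname{Hom}(J_X,J)\otimes\mathbb Q_\ell$ with $\varphi\psi^\dagger=1$. We expand the relation
$$\operatorname{pr}_{Y*}\big(\Gamma\cup\langle v-u,\psi u_X\rangle\big)=0\quad\text{in }H^2(Y_U,\mathbb Q_\ell).$$
We use the vanishing of $H^2(U,-)$ and the formulas
$$\operatorname{pr}_{Y*}\langle\alpha u_X,\beta u_X\rangle=\operatorname{tr}(\alpha\beta^\dagger),\qquad
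\operatorname{pr}_{Y*}\big(\langle\alpha u_X,c\rangle\langle\beta u_X,u\rangle\big)=-\langle\beta\alpha^\dagger c,u\rangle .$$

The terms without $c$ are algebraic. The only terms containing $c$ that survive the pushforward are
$$-\langle\varphi u_X,u\rangle\langle c,\psi u_X\rangle,\qquad-\langle c,u\rangle\langle\varphi u_X,\psi u_X\rangle,\qquad-\tfrac1g\langle c,\varphi u_X\rangle\langle u,\psi u_X\rangle .$$
Together they contribute $(1-2g+1/g)\langle c,u\rangle$.

So $\langle c,u\rangle$ is algebraic and has degree zero on fibres. The map $c\mapsto\langle c,u\rangle$ is injective, and it identifies Kummer classes of points with classes of degree zero line bundles. Hence $c$ is algebraic.

By (6.1), we can therefore write
$$F^*\delta=\sum_i\lambda_ia_i,\qquad\lambda_i\in\mathbb Q_\ell,\quad a_i:Z_U\to J_U .$$
Also $\Gamma$ is algebraic on $Z_U$. It is then algebraic on $\mathcal Z$, since the kernel of restriction is spanned by boundary divisors.

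### Step 3: a nef class that kills Γ

Fix an embedding $\mathbb Q_\ell\hookrightarrow\mathbb C$ and regard $\Gamma$ as a complex numerical divisor class. Define the real adelic class
$$H=\sum_{i,j}\lambda_i\bar\lambda_j\,(a_i,a_j)^*\hat{\mathcal P}.$$
The coefficient matrix is positive semidefinite. By (N), $H$ is a limit of nef $\mathbb R$-divisors $H_m$ on a tower of normal projective birational modifications $\mathcal Z_m\to\mathcal Z$.

Let $D$ be a very general very ample divisor on some $\mathcal Z_m$. Its pullbacks to the later modifications are its strict transforms. So $H\cdot\Gamma\cdot D$ can be computed on a test surface resolving $D$. By Lemma 4.2 it equals $\sum_j\bar\lambda_j\,\Gamma\cdot\langle F^*\delta,a_j\rangle$, which is zero by Proposition 5.1(a). By linearity and passage to the limit,
$$H\cdot\Gamma\cdot D=0\ \text{ for all Cartier divisors }D\text{ on all }\mathcal Z_m,\qquad H^2\cdot\Gamma=0.\tag{6.2}$$
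In the same way, Proposition 5.1(b) gives a numerical relation on $\mathcal Z$:
$$\Gamma\cdot(\Gamma+\omega)\equiv0.\tag{6.3}$$

Let $\Lambda$ be the class of a general fibre over $B$. Write $\|\alpha\|^2=\operatorname{tr}(\alpha\bar\alpha^\dagger)$ for the positive definite Rosati form. On a general fibre, $H$ has degrees $\|\varphi\|^2$ and $2g$ on the two factors, and its mixed part is $-2\langle(\operatorname{Re}\varphi)u_X,u\rangle$. Therefore
$$H^2\cdot\Lambda=4g\|\varphi\|^2-4\|\operatorname{Re}\varphi\|^2>0.\tag{6.4}$$

Put $\Theta=-\Gamma\cdot\bar\Gamma$. By (6.1), $\Gamma$ has degree one on $\{x\}\times Y$, so it is numerically nonzero on a general fibre. The Hodge index theorem on that fibre, with (6.2) and (6.4), gives
$$\Theta\cdot\Lambda>0.\tag{6.5}$$

### Step 4: the Hodge index theorem on every divisor

Suppose from now on that the proposition is false. We claim that
$$\Theta\cdot E\ge0\quad\text{for every prime divisor }E\subset\mathcal Z.\tag{6.6}$$
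By the Hodge index theorem, it suffices to find a nef, numerically nonzero class orthogonal to $\Gamma$ on a resolution of $E$. There are four cases.

*(i) $E$ dominates $B$.* On a test surface resolving $E$, take $\sum\lambda_i\bar\lambda_j\langle a_i,a_j\rangle$. This class is nef by Lemma 4.2, and it is orthogonal to $\Gamma$ by Proposition 5.1(a).

Let $C$ be a normalised component of the geometric generic fibre, with projections $p,q$. The degree of the class on $C$ is $\|\varphi p_*-q_*\|^2$. If this were zero, both $p$ and $q$ would be nonconstant, and $C$ would satisfy the proposition. So the class is nonzero.

*(ii) $E$ lies above a point $b$ where $\mathcal Y_b$ is smooth.* Here $J$ extends to an abelian scheme, and the $a_i$ extend because $\mathcal Z$ is regular. Near this fibre, $H$ is therefore given by a relatively nef $\mathbb R$-line bundle on $\mathcal Z$. The surface $E$ is the product of a curve with $\mathcal Y_b$, and $H|_E$ has degree $2g$ on the second factor. It is orthogonal to $\Gamma$ by (6.2).

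In the remaining cases, $\mathcal Y_b$ is singular and $E$ corresponds to a vertex $(x,y)$ of the triangulation.

*(iii) $y\ne f_b(x)$.* Proposition 5.1(c), applied to general very ample surfaces, gives $\Gamma\cdot E\equiv0$. So $\Theta\cdot E=0$.

*(iv) $y=f_b(x)$.* Since $\Sigma_Y$ has no separating edges, there is a simple oriented cycle $z$ through $y$. On the ball of radius $1/3$ about $y$, let $\eta$ be the function with $\eta(y)=0$ whose slope on an oriented edge $e'$ is the coefficient $z(e')$.

The outgoing slopes of $\eta$ at $y$ sum to zero. The same holds for $\eta\circ f_b$ at $x$. This is clear if $x$ is interior to an edge. If $x$ is a vertex, it is (3.1) for a character $\chi$ with $\chi(\gamma_{e'})=z(e')$ for all $e'$. Such a character exists because $z$ is a cycle.

Let $E_i$ be the other boundary components meeting $E$. Let $m_i$ be their multiplicities in the fibre and $(x_i,y_i)$ their vertices. Put
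$$R=\sum_im_i\big(\eta(y_i)-\eta(f_b(x_i))\big)E_i .$$

A piecewise affine function on a dual graph defines a vertical $\mathbb Q$-divisor on a toroidal blow-up of the surface. If its slopes at a point sum to zero, that divisor has degree zero on the corresponding component. Near $E$, after a further subdivision, $R$ is the difference of the pullbacks of two such divisors. Hence $R|_E\equiv0$. On the other hand $R\neq0$, because $\eta$ is not constant near $y$.

Write $R=R_+-R_-$ with $R_\pm$ effective and without common components. Their restrictions to $E$ are numerically equivalent effective divisors, without common components and not both zero. So $R_+|_E$ is nef and nonzero. Every component of $R_+$ falls under case (iii), so $R_+|_E$ is orthogonal to $\Gamma$. This proves (6.6).

### Step 5: the contradiction

By (A), $\omega-2\kappa\Lambda$ is nef for some $\kappa>0$. Put
$$D=\operatorname{Re}\Gamma+\omega-\kappa\Lambda .$$
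By (6.2) and (6.4), $H^2D\ge\kappa H^2\Lambda>0$.

Write $D=A_1-A_2$ with $A_1,A_2$ ample. Uniformly in $m$,
$$(H_m+\epsilon A_1)^3-3\epsilon(H_m+\epsilon A_1)^2A_2=H_m^3+3\epsilon H_m^2D+O(\epsilon^2).$$
Since $H_m^3\ge0$, (S) shows that $H_m+\epsilon D$ is big for some fixed $\epsilon>0$ and all large $m$.

Push forward to $\mathcal Z$, apply (6.6), and let $m\to\infty$. Using (6.2) and (6.3), we get
$$0\le\Theta\cdot(H+\epsilon D)=-\epsilon\kappa\,\Theta\cdot\Lambda .$$
This contradicts (6.5). ∎

## 7. Proof of Proposition 2.2

Let $\mathcal C$ be the minimal desingularisation of $\mathcal Y$. Put $A=\operatorname{End}_{\pi(U)}(V)$.

**Lemma 7.1.** *The bilinear form $(\alpha,\beta)\mapsto\omega\cdot\langle\alpha u,\beta u\rangle$ on $A$ is nondegenerate.*

*Proof.* The form equals $\tau(\beta^\dagger\alpha)$, where $\tau(\alpha)=\omega\cdot\langle\alpha u,u\rangle$.

Descend the varieties and the endomorphisms of $J$ to a finitely generated field $k_0\subset k$. By (T), $V$ is semisimple under the Galois group of $k_0(B)$, hence under its geometric normal subgroup. So $A$ is semisimple, and $\tau(\alpha)=\operatorname{tr}(s\alpha)$ for a unique $s\in A$.

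Once Tate twists are restored, the construction of §4.3 is canonical. Thus $\tau$ is Galois invariant, and so is $s$. By (T), $s\in\operatorname{End}(J)\otimes\mathbb Q_\ell$.

On $\operatorname{End}(J)\otimes\mathbb Q$ the form is rational, by Lemma 4.2. It is positive definite there: for $\alpha\ne0$, the class $\langle\alpha u,\alpha u\rangle$ is nef of positive fibre degree, and $\omega$ is ample on $\mathcal Y$. So the form is nondegenerate on $\operatorname{End}(J)\otimes\mathbb Q_\ell$. Hence $s$ is invertible, and the form is nondegenerate on $A$. ∎

Let $\mathcal G$ be the profinite group of automorphisms of $\pi(Y)$ over $\pi(U)$. Each $\theta\in\mathcal G$ acts on $V$ by a symplectic similitude $\varphi_\theta$, say with multiplier $\mu$.

We first show that $\theta^*u=\varphi_\theta u$. Write $\theta^*u=\varphi_\theta u+c$. In $H^3(Y_U,V)=H^1(U,V)$ we have $\langle u,u\rangle\cup u=2g\,\xi\cup u=0$, because $y-\xi$ sums to zero over a canonical divisor. Applying $\theta^*$ and expanding gives $(2g-2)\mu c=0$. So $c=0$.

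By Lemma 3.2 for $\theta$ and $\theta^{-1}$, each $\theta_b$ is an automorphism of the graph $\Sigma_Y$. The pairs of meridians belonging to the oriented edges form finitely many disjoint compact conjugacy classes. Hence all the $\theta_b$ are trivial for $\theta$ in an open subgroup.

For such $\theta$, the map $F_\theta=(\theta,1)$ is a virtual morphism $\mathcal C\rightsquigarrow\mathcal W$. Put $\Phi_\theta=F_\theta^*\mathcal O(\mathcal D)$. Proposition 5.1(a) gives
$$\Phi_\theta\cdot\langle(\varphi_\theta-1)u,\beta u\rangle=0\qquad\text{for all }\beta\in A.\tag{7.1}$$

As $\theta\to1$, the class $\Phi_\theta$ tends ℓ-adically to $\Phi_1=-\omega$. Indeed, modulo $\ell^n$ the extension of $\mathcal O(\mathcal D)$ comes from a finite quotient of $\pi(\mathcal W)$. Moreover, for each meridian $t$, the element $F_\theta(t)$ stays in the conjugacy class of $F_1(t)$, and the marking is continuous on that class.

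By Lemma 7.1, the form $\Phi_\theta\cdot\langle\alpha u,\beta u\rangle$ is therefore nondegenerate for $\theta$ near $1$. For these $\theta$, (7.1) gives $\varphi_\theta=1$. So $\mathcal G\to\operatorname{GL}(V)$ has open kernel. ∎

## 8. Proofs of the main results

**Lemma 8.1.** *Let $X,Y$ be proper hyperbolic curves over an algebraically closed field. An element of $\operatorname{Mor}(X,Y)$ is determined by its action on the rational Tate modules. If $\varphi:V_\ell J_X\to V_\ell J_Y$ satisfies $\varphi p_*=q_*$ for nonconstant maps $p:C\to X$ and $q:C\to Y$ from a smooth proper curve, then $\varphi$ comes from $\operatorname{Mor}(X,Y)$.*

*Proof.* Embed $Y$ in $J_Y$. No nonzero translation preserves $Y$, which gives the first assertion. It also shows that multiplication by any $N\geq1$ is generically injective on the points of $Y$.

Take $N=\deg p$. Then $N\varphi=q_*p^*$ is a homomorphism of Jacobians, so $[N]\circ q:C\to J_Y$ factors through $p$. Hence $q$ is constant on the general fibres of $p$. It therefore factors through $p$ after composition with a power of Frobenius. ∎

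### Proof of Theorems A and B

We return to the notation of §1. Let $f:\Pi_X\to\Pi_Y$ be as in either theorem.

**Reduction to one variable.** Some coordinate of the moduli point of $Y$ is transcendental over $k$. Complete it to a transcendence basis, adjoin the other members to $k$, and take the algebraic closure. After a further extension of constants, we obtain an uncountable algebraically closed field $k'$ such that $K'=Kk'$ is a function field of one variable over $k'$ and $Y$ is not isotrivial over $k'$.

**Choice of covers.** Consider open subgroups $\Delta'\subset f(\Delta_X)$ that are normal in $\Pi_Y$. Let $Y'$ and $X'$ be the smooth compactifications of the geometric covers given by $\Delta'$ and $f^{-1}(\Delta')$.

For small $\Delta'$, the curve $Y'$ has genus at least two and is ramified above every cusp. It is then not isotrivial. Otherwise its deck group, its quotient and the branch locus would all descend to $k'$.

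We use the cofinal family of those $\Delta'$ for which $Y'$ is the mod ℓ homology cover of such a proper curve. The stable fibres of a homology cover have no loops and no separating nodes. Indeed, loops unwind, edges above a nonseparating edge are nonseparating, and the edges above a separating edge form a complete bipartite graph on the components of the preimages of its two sides.

**Passage to the compactifications.** After a finite extension of $K$, the map $f$ induces a surjection $\Pi_{X'}\to\Pi_{Y'}$. In Theorem B this follows from the hypothesis on cusps.

In Theorem A, suppose that a cuspidal inertia element had nontrivial image in $\Delta_{Y'}$. That image would survive in the abelianisation of some open subgroup containing it. This is impossible, because cuspidal inertia has Frobenius weight $-2$ and the first homology of a proper curve has weight $-1$.

Now extend $K'$ finitely so that the curves have stable reduction and rational ℓ-torsion, and choose $U$ as in §2. Both outer actions factor through $\pi(U)$. So the kernel of $G_{K'}\to\pi(U)$ lifts canonically to the centraliser of each geometric group. Since $\Delta_{Y'}$ has trivial centre, $f$ respects these lifts. It therefore descends to a map $\pi(X')\to\pi(Y')$.

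**Algebraicity.** We claim that the induced map $\varphi':V_\ell J_{X'}\to V_\ell J_{Y'}$ lies in $\operatorname{Hom}(J_{X'},J_{Y'})\otimes\mathbb Q_\ell$. In Theorem A this is (T).

In Theorem B, descend $U,X',Y'$ to a finitely generated field of constants. Each Galois conjugate of the isomorphism $\pi(X')\to\pi(Y')$ differs from it by an automorphism of $\pi(Y')$ over $\pi(U)$. By Proposition 2.2, the Galois orbit of $\varphi'$ is finite. Now (T) applies over a finite extension.

**Construction of the morphism.** After a further finite extension of $K'$, apply Proposition 2.1 to $Y'$ and the mod ℓ homology cover of $X'$. By Lemma 8.1, $\varphi'$ is induced by a unique $h'\in\operatorname{Mor}(X',Y')$.

Uniqueness shows that the $h'$ are defined over $\bar K$ and are compatible with the transition maps. It also shows that they are equivariant for $\Pi_X$, acting on $Y'$ through $f$. So they descend to a morphism $h$ between the compactifications of $X$ and $Y$, with Frobenius inverted.

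The morphism $h$ maps $X$ into $Y$, because the tower $X'$ is unramified over $X$ while the tower $Y'$ has unbounded ℓ-power ramification over each cusp. The $h'$ form an $f$-equivariant map of universal covers, so $h$ induces $f$.

Any morphism inducing $f$ lifts to such an equivariant system. By Lemma 8.1 it equals $h$. This proves Theorem A.

In Theorem B, $X'$ and $Y'$ have the same genus, at least two. So each $h'$ is an isomorphism up to Frobenius. The ramification argument also applies to the inverse, and $h\in\operatorname{Iso}(X,Y)$. ∎

The construction uses only the induced pro-ℓ homomorphisms on a cofinal family of covers. It therefore proves both theorems for the geometrically pro-Σ tame fundamental group as well, for any set of primes Σ containing ℓ.

### Proof of Corollary C

Since $\Delta_Y$ has trivial centre, outer isomorphisms that intertwine the monodromies correspond to isomorphisms of the groups $\Pi$ over $G_K$, modulo $\operatorname{Inn}(\Delta_Y)$. Apply Theorem B.

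For (1) in characteristic $p$, note that different Frobenius twists of a non-isotrivial curve are not isomorphic. So an automorphism of the perfection is an automorphism of the curve over $K^{\rm perf}$. It is defined over $K$ because the automorphism scheme is unramified. ∎

### Proof of Corollary D

Necessity is clear. For sufficiency, [St, §3 and 4.1–4.4] reduces the statement, using only the prime ℓ, to the following: a family with trivial outer pro-ℓ monodromy over a connected reduced variety over an algebraically closed field is constant.

The group $\operatorname{Out}^c(\Delta)$ is infinite. By Corollary C(1), such a family is therefore isotrivial on every irreducible component. It also carries a level $\ell^2$ structure, so its map to the fine moduli scheme is constant. ∎
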